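# Exceptional branch data have bounded genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Song, Wen and Zhang proved that every branch datum of prime degree over the sphere that satisfies the Riemann–Hurwitz condition is realizable. We prove that the same holds in every degree $d\ne4$ once the genus of the source exceeds an absolute constant. For large $d$, genus at least $7$ suffices. For almost all even $d$, and for $d=p+1$ with $p\ge 11$ prime, the exact threshold is $3$.

## 1. Introduction

For a partition $\Lambda$, let $|\Lambda|$ be its sum, $\ell(\Lambda)$ its number of parts, and $v(\Lambda)=|\Lambda|-\ell(\Lambda)$. A *datum* of degree $d$ and genus $g\ge0$ is a finite list of partitions $\Lambda_i\ne(1^d)$ of $d$ with
$$\sum_i v(\Lambda_i)=2d-2+2g .$$
For a *triple* of partitions this reads $\sum\ell(\Lambda_i)=d+2-2g$. A datum is *realizable* if it is the list of ramification profiles of a connected branched cover of $S^2$, and *exceptional* otherwise. Put
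$$\gamma(d)=\inf\{g_0\ge0:\ \text{every datum of degree } d \text{ and genus}\ge g_0\text{ is realizable}\}.$$

**Previous results.**

- Song, Wen and Zhang [SWZ] proved the prime-degree conjecture: $\gamma(p)=0$ for every prime $p$.
- Edmonds, Kulkarni and Stong [EKS] showed that $\gamma(d)\ge1$ for composite $d$, that $\gamma(4)=\infty$, and that $\gamma(d)\le\lceil (d-1)/2\rceil$ for $d\ne4$. To my knowledge this linear bound was the best one valid in general degree.
- The problem is solved for triples containing a *hook* $(e,1^{d-e})$ [Bo], for data containing a two-part partition [BP], and, by computer, for triples of degree at most $31$ [WL].
- Zieve's conjecture predicts realizability under gcd and lcm conditions. It has been reduced to triples [LS].

We replace the linear bound by a constant, with no hypothesis on the number or the shape of the partitions.

**Theorem A.**

1. We have $\gamma(d)\le7$ for all sufficiently large $d$, and $\gamma(d)\le5$ for all sufficiently large odd $d$.
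2. For every $A>0$, we have $\gamma(d)=3$ for all but $O_A(X/\log^AX)$ even integers $d\le X$.
3. Only finitely many exceptional data have degree $d\neq4$ and genus at least $7$. In particular $\sup_{d\ne4}\gamma(d)<\infty$.

The second result has no largeness assumption and includes genus $0$.

**Theorem B.** Let $p$ be an odd prime. A triple of degree $p+1$ and genus $g$ is realizable if at most $g+1$ of its partitions have no part equal to $1$. In particular it is realizable whenever $g\ge2$. Moreover $\gamma(p+1)=3$ for every prime $p\ge11$.

Theorem A gives Zieve's conjecture in genus at least $7$, up to finitely many data. It does not classify the exceptions of small genus. I do not claim that $5$ and $7$ are optimal, and "sufficiently large" is not made explicit.

**Method.** As in [SWZ], we build a degenerate cover in characteristic $p$ and lift it by a theorem of Wewers. Here the degree is $d=p+k$, and an arbitrary three-point cover of degree $k<p$ is attached to the inseparable part (Theorem 3). We then show that the attachment can be arranged at a cost of two in the genus threshold (Proposition 6). At most three such steps lead from a large degree to a prime.

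## 2. Results used

### Known realizability results

**(R1)** $\gamma(p)=0$ for $p$ prime [SWZ, Theorem 1.1].

**(R2)** A datum with $d\ne4$ and $\sum v(\Lambda_i)\ge3(d-1)$ is realizable [EKS, Theorem 5.4].

**(R3)** A triple containing a hook is realizable if $g\ge1$. It is also realizable if $g=0$ and the parts of the other two partitions, taken together, have gcd $1$ ([Bo]; see also the introduction of [SX]).

**(R4)** Let $d>8$. A datum is realizable in each of these cases ([EKS, Propositions 5.2, 5.3], [BP, Theorem 3.1]):

- it contains $(d)$;
- it contains $(d-1,1)$ and $g\ge1$;
- it contains a two-part partition and $g\ge2$.

**(R5)** Given partitions $\Lambda,\Lambda'$ of $d$, there are permutations of these types whose product has a type $\Pi$ as follows [EKS, §4]. If $v(\Lambda)+v(\Lambda')\le d-1$, then $v(\Pi)=v(\Lambda)+v(\Lambda')$. If $\Lambda=\Lambda'=(2^{d/2})$, then $\Pi=(d/2,d/2)$. In all other cases $\Pi$ is $(d)$ or $(d-1,1)$.

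**Lemma 1.** Let $d>8$ and $g\ge3$. If all triples of degree $d$ and genus $g$ are realizable, then so are all data of degree $d$ and genus $g$.

*Proof.* A datum of positive genus has at least three partitions. We induct on their number, so suppose there are at least four. Replace two partitions of smallest $v$ by the partition $\Pi$ of (R5). It suffices to realize the shorter list, since factoring one entry of a transitive tuple of permutations with product $1$ gives another such tuple.

In the first case of (R5) the genus is unchanged and induction applies. In the second it becomes $g-1\ge2$, and (R4) applies. In the third, the untouched partitions contribute at least half of $2d-2+2g$. The new total is therefore at least $(d-1+g)+(d-2)\ge2d$, and it is even. So the new genus is at least $1$, and (R4) applies. ∎

### Goldbach's problem for almost all even numbers

**(G)** For every $A>0$, all but $O_A(X/\log^AX)$ even $n\le X$ have at least $11$ representations $n=p+q$ with $p,q$ prime and $60\le q\le n/7$.

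This is the classical theorem of Chudakov, van der Corput and Estermann, in the form
$$\sum_{X/2<n\le X}\Big|\sum_{p+q=n,\ q\le X/14}\log p\,\log q-\mathfrak S(n)\frac X{14}\Big|^2\ll_A\frac{X^3}{\log^AX}.$$
See [V, §3.2]; cutting off one of the two exponential sums at $X/14$ does not affect that proof. The singular series satisfies $\mathfrak S(n)\ge1$ for even $n$, so (G) follows by summing over dyadic ranges.

### Lifting from characteristic $p$

Let $p$ be odd and $\mathbb F=\overline{\mathbb F}_p$.

A *deformation datum* $(Z,\omega)$ consists of a connected Galois cover $Z\to\mathbb P^1_{\mathbb F}$, with group $H_0$ of order prime to $p$, and a nonzero logarithmic differential $\omega$ on $Z$. We require $\beta^*\omega=\chi(\beta)\omega$ for a character $\chi:H_0\to\mathbb F_p^\times$, which need not be injective.

For $\xi\in Z$ over $\tau\in\mathbb P^1$, the *invariant* at $\tau$ is
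$$\sigma=(\operatorname{ord}_\xi\omega+1)/|\operatorname{Stab}_{H_0}(\xi)|.$$
The point $\tau$ is *critical* unless the numerator and the denominator both equal $1$.

A *tail* is a connected Galois cover $W\to\mathbb P^1_{\mathbb F}$, étale outside $\{0,\infty\}$ and tame over $0$, with a point $\eta$ over $\infty$ whose inertia group is $P\rtimes H$. Here $|P|=p$ and $p\nmid|H|$. Its *invariant* is $\sigma=h/|H|$, where $h$ is the lower ramification jump of $P$. Thus $\sigma$ is the positive upper jump, and it is unchanged by taking the compositum with a tame extension. The tail is *primitive* if $\sigma<1$ and it is branched over $0$. It is *new* if $1<\sigma<2$ and it is unbranched over $0$.

**(W) Wewers's lifting theorem** [W1, Theorem 3, Definition 2.13, Corollary 4.6; for the inertia groups, Lemma 1.4]. Let $G$ be a finite group whose order is divisible by $p$ but not by $p^2$. Let $(Z,\omega)$ be a deformation datum with $P\rtimes_\chi H_0\le G$, where $|P|=p$. Suppose its critical points $\tau_j$ are $0,1,\infty$, with invariants in $(0,1)$, and possibly others, with invariants in $(1,2)$.

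For each $j$ choose $\xi_j$ over $\tau_j$, with stabilizer $H_j$, and a primitive or new tail $(W_j,\eta_j)$ with group $G_j\le G$. Assume that:

- the tail $W_j$ has the same invariant as $\tau_j$, and its inertia group at $\eta_j$ is $P\rtimes H_j$;
- $H_j$ acts by inverse characters on the tangent lines to $Z$ at $\xi_j$ and to $W_j/P$ at the image of $\eta_j$;
- $P$, $H_0$ and the $G_j$ generate $G$.

Then there is a connected three-point $G$-cover in characteristic $0$ whose inertia groups are conjugate to the inertia groups over $0$ of the three primitive tails.

We also use three facts from [SWZ]. In the first two, $w_1,w_2,w_3\ge1$ and $g_4\ge0$ are integers with $w_1+w_2+w_3+2g_4=p-1$.

**(S1)** There is a deformation datum with injective character and invariants $w_i/(p-1)$ at $0,1,\infty$. If $g_4=0$ it has no other critical point. If $g_4>0$ it has exactly one more, with invariant $1+2g_4/(p-1)$ ([SWZ, Propositions 7.10, 7.11], based on [W2]).

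**(S2)** If $g_4>0$, there is a degree-$p$ cover of $\mathbb P^1_{\mathbb F}$, totally ramified at $\infty$, whose Galois closure is a new tail of invariant $1+2g_4/(p-1)$ [SWZ, Lemma 6.1].

**(S3)** A separable degree-$p$ extension of $\mathbb F((z))$ whose Galois closure has positive upper jump $\sigma$ has different exponent $(p-1)(1+\sigma)$ [SWZ, Lemma 5.4].

## 3. Differentials with prescribed residues

Let $c_1,\dots,c_M$ be integers prime to $p$ whose sum is divisible by $p$, with $M\ge2$. Call this list *solvable* if there are distinct $a_i\in\mathbb F$ and $C\in\mathbb F^\times$ with
$$\sum_i\frac{c_i}{y-a_i}=\frac{C}{\prod_i(y-a_i)}.\tag{1}$$
A *block* is a nonempty set $I$ of indices with $\sum_{i\in I}c_i\equiv0\pmod p$.

The lists in [SWZ] have no proper block, and there Henrio's criterion [He] applies. We need to allow proper blocks. For related counts see [Su] in characteristic $0$ and [BWZ, FR] in characteristic $p$. We prove the case we need.

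**Lemma 2.** Suppose that $M\le p+1$ and that the indices cannot be partitioned into three blocks. Put
$$N=(M-2)!-\sum_{\{I,I'\}}(|I|-1)!\,(|I'|-1)!,$$
where the sum is over unordered partitions of the indices into two blocks. Then $N\ge0$, and the list is solvable if $N>0$.

*Proof.* The case $M=2$ is clear. Expanding at $y=\infty$ shows that, for distinct $a_i$, condition (1) is equivalent to
$$\sum_ic_i\,\phi(a_i)=0\quad\text{for all polynomials $\phi$ of degree}\le M-2.\tag{2}$$
This system is invariant under affine changes of $y$. Nonconstant tuples $(a_i)$ modulo such changes form $\mathbb P^{M-2}$, and (2) is given there by equations of degrees $1,\dots,M-2$.

At a solution with distinct coordinates, the Jacobian $(qc_ia_i^{q-1})_{1\le q\le M-2,\ i}$ has full rank by Vandermonde. Such a solution is isolated, of multiplicity $1$.

If a solution has at most $M-1$ distinct coordinates, Lagrange interpolation shows that each level set of $i\mapsto a_i$ is a block. These degenerate solutions therefore correspond bijectively to the partitions $\{I,I'\}$. So the solution set is finite. By Bézout's theorem, it remains to show that the solution attached to $\{I,I'\}$ has multiplicity $(m-1)!(m'-1)!$, where $m=|I|$ and $m'=|I'|$.

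Normalize one coordinate in $I$ to be $0$ and one in $I'$ to be $1$. Write $a_i=x_i$ on $I$ and $a_i=1+x'_i$ on $I'$. A derivative $\phi'$ of degree at most $M-3$ can be prescribed freely and uniquely modulo $y^{m-1}$ and $(y-1)^{m'-1}$. Since $M-2<p$ and $I,I'$ are blocks, (2) is equivalent to a system
$$\sum_{I}c_ix_i^q+\cdots=0\quad(1\le q<m),\qquad \sum_{I'}c_ix_i'^{\,q}+\cdots=0\quad(1\le q<m').$$
The omitted terms are multiples of the $x_i^m$ and the $x_i'^{\,m'}$. Give each $x_i$ weight $m'$ and each $x_i'$ weight $m$. The displayed sums then have weight less than $mm'$, so they are the initial forms.

These forms have only the trivial common zero. Otherwise interpolation would split $I$ or $I'$ into at least two blocks, contrary to the hypothesis. Hence they form a regular sequence, and the multiplicity is the product of their degrees, $(m-1)!(m'-1)!$. ∎

## 4. The gluing theorem

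In this section and the next, $d=p+k$ with $p$ an odd prime and $1\le k<p$.

Let $\Lambda$ be a partition of $d$ with no part equal to $p$. A *cut* of $\Lambda$ is a splitting $\Lambda=\Lambda^+\sqcup\Lambda^-$ of its parts, together with a possibly empty partition $\mu$ such that $|\Lambda^-|+|\mu|=k$. A cut has:

- a *profile* $\nu=\Lambda^-\sqcup\mu$, which is a partition of $k$;
- a *type* $(s,t)=(\ell(\nu),\ell(\mu))$;
- a *list*, consisting of the parts of $\Lambda^+$ and the negatives of the parts of $\mu$.

The list has sum $p$ and at least two entries, all prime to $p$. Call the cut *good* if its list is solvable or has more than $p$ entries. The second alternative is only a convenience, since the hypotheses of the next theorem rule it out.

**Theorem 3.** Let $(\Lambda_1,\Lambda_2,\Lambda_3)$ be a triple of degree $d$ and genus $g$ with no part equal to $p$. Choose good cuts of the $\Lambda_i$, with profiles $\nu_i$ and types $(s_i,t_i)$. Put $S=\sum s_i$ and $T=\sum t_i$. Suppose that:

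1. some connected degree-$k$ cover $Y\to\mathbb P^1_{\mathbb C}$, unbranched outside $\{0,1,\infty\}$, has profiles $\nu_1,\nu_2,\nu_3$ there;
2. $T\ge1$ and $S-2T\ge k-2g$.

Then $(\Lambda_1,\Lambda_2,\Lambda_3)$ is realizable.

*Proof.* The $i$th list has $M_i=\ell(\Lambda_i)-s_i+2t_i$ entries. Put $w_i=M_i-1\ge1$. Riemann–Hurwitz for $Y$ gives $S\equiv k\pmod2$, so $S-2T-k+2g=2g_4$ for an integer $g_4\ge0$. Then
$$w_1+w_2+w_3=(d+2-2g)-S+2T-3=p-1-2g_4 .$$
In particular $M_i\le p$, so all three lists are solvable.

Let $S_d$ act on $\Omega=\mathbb F_p\sqcup\{1,\dots,k\}$, and let $P$ be the group of translations of $\mathbb F_p$. Its normalizer is $P\rtimes K$ with $K=\mathbb F_p^\times\times S_k$. The group $K$ acts on $P$ through its first projection $\chi$.

*Step 1: the central component.* Since $k<p$, the monodromy group of $Y$ has order prime to $p$. By Grothendieck's specialization theorem, a connected cover with the same profiles exists over $\mathbb F$.

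Let $Z$ be the compositum of its Galois closure with the cyclic cover of (S1), and let $\omega$ be the pullback to $Z$ of the differential of (S1). The character of $\omega$ and the action on the $k$ sheets together embed $H_0=\operatorname{Gal}(Z/\mathbb P^1)$ in $K$. The image is transitive on $\{1,\dots,k\}$.

A tame pullback multiplies $\operatorname{ord}\omega+1$ and the order of the stabilizer by the same factor. So $(Z,\omega)$ has the critical points $\tau_j$ and invariants $\sigma_j$ of (S1). Here $j=1,2,3$, and also $j=4$ if $g_4>0$.

Put $\nu_4=(1^k)$. Choose $\xi_j$ over $\tau_j$, with cyclic stabilizer $H_j\le K$. Every generator of $H_j$ has cycle type $\nu_j$ on $\{1,\dots,k\}$.

*Step 2: the tails.* For $j\le3$, take a solution of (1) for the $j$th list and put $u_j=\prod_i(y-a_i)^{c_i}$. Then
$$\frac{du_j}{u_j}=\frac{C\,dy}{\prod_i(y-a_i)}.$$
So $u_j$ is separable and étale outside $\{0,\infty\}$. Its profile over $0$ is $\Lambda_j^+$. Its profile over $\infty$ is $(p)\sqcup\mu_j$, with the part $p$ at $y=\infty$. The different exponent at that point is $\operatorname{ord}_\infty d(1/u_j)=p+M_j-2$. By (S3), the upper jump there is $w_j/(p-1)=\sigma_j$.

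Take the disjoint union of $u_j$ with one cover $y\mapsto y^e$ for each part $e$ of $\Lambda_j^-$. This has degree $d$, tame profile $\Lambda_j$ over $0$, and profile $(p)\sqcup\nu_j$ over $\infty$. For $j=4$, take instead the cover of (S2) together with $k$ trivial sheets.

In each case let $W_j$ be the connected Galois closure. Its group $G_j$ acts faithfully on the $d$ sheets. Choose $\eta_j$ over $\infty$. Since $d<2p$, the wild inertia group at $\eta_j$ is generated by a $p$-cycle. Thus $W_j$ is a tail of invariant $\sigma_j$, primitive for $j\le3$ and new for $j=4$.

Label the sheets by $\Omega$ so that the inertia group is $P\rtimes H_j'$, with $H_j'$ cyclic. An affine map of $\mathbb F_p$ of order prime to $p$ has a fixed point. After translating the labels we may therefore assume $H'_j\le K$. Every generator of $H_j'$ has cycle type $\nu_j$ on $\{1,\dots,k\}$.

*Step 3: matching the inertia groups.* Fix $j$. Let $\psi$ and $\psi'$ be the faithful characters by which $H_j$ and $H'_j$ act, through pullback, on the cotangent lines of $Z$ and $W_j/P$ at the chosen points. Put $h=\sigma_j|H_j|$ and $h'=\sigma_j|H'_j|$. We claim that
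$$\chi|_{H_j}=\psi^{h},\qquad \chi|_{H_j'}=\psi'^{\,-h'}.\tag{3}$$

The first identity is the leading term of $\beta^*\omega=\chi(\beta)\omega$. For the second, write $W_j\to W_j/P$ locally as $x^p-x=f(z)$, where $f$ has a pole of order $h'$, which is prime to $p$. For $\beta\in H'_j$, the function $\beta^*x-\chi(\beta)x$ is $P$-invariant. Hence $\beta^*f-\chi(\beta)f=\theta^p-\theta$ for some $\theta\in\mathbb F((z))$. The right side cannot have a pole of order exactly $h'$. So the leading terms on the left cancel, which proves (3).

By (3), the orders of $\chi(H_j)$ and $\chi(H'_j)$ both equal the denominator of $\sigma_j$ in lowest terms. So $|H_j|$ and $|H_j'|$ both equal the lcm of this denominator and the parts of $\nu_j$. In particular $h=h'$.

Choose generators $\beta$ of $H_j$ and $\beta'$ of $H'_j$ with $\psi'(\beta')=\psi(\beta)^{-1}$. Then $\chi(\beta)=\chi(\beta')$ by (3), and both have cycle type $\nu_j$ on $\{1,\dots,k\}$. After relabelling these $k$ sheets of the tail, $\beta'=\beta$. The first two conditions of (W) now hold.

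*Step 4: lifting.* Let $G\le S_d$ be generated by $P$, $H_0$ and the $G_j$. Since $d<2p$, the prime $p$ divides $|G|$ exactly once.

The group $P$ is transitive on $\mathbb F_p$, and $H_0$ is transitive on $\{1,\dots,k\}$. Some $\mu_j$ is nonempty because $T\ge1$. For this $j$, the $G_j$-orbit containing $\mathbb F_p$ has size $\deg u_j=p+|\mu_j|>p$. So $G$ is transitive on $\Omega$.

By (W) there is a connected three-point $G$-cover in characteristic $0$, hence one over $\mathbb C$, whose inertia groups have orbit sizes $\Lambda_1,\Lambda_2,\Lambda_3$ on $\Omega$. Its quotient by a point stabilizer realizes the triple. ∎

## 5. Constructing good cuts

**Lemma 4.** Consider a cut $(\Lambda^+,\Lambda^-,\mu)$.

(a) If every part of $\Lambda^+$ exceeds $|\mu|$, the cut is good. This includes the case where $\mu$ is empty.

(b) Suppose that $\mu=(n)$ and that $\Lambda^+$ has a part $e>n$. If the cut is not good, then $e<p$ and all other parts of $\Lambda^+$ equal the same divisor of $n$.

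(c) Suppose that $\mu=(n)$ and that all parts of $\Lambda^+$ are less than $n$. Then for some part $e$ of $\Lambda^+$, moving $e$ to $\Lambda^-$ and replacing $n$ by $n-e$ gives a good cut.

*Proof.* Every sublist has integer sum strictly between $-p$ and $2p$. So every block has integer sum $0$ or $p$.

(a) In a partition into two blocks, one block has integer sum $0$. It must contain a positive entry, and then its sum is positive. So there is no such partition, and Lemma 2 applies with $N=(M-2)!$.

For (b) and (c), put $R=\ell(\Lambda^+)$. A block not containing $-n$ has sum $p$, and there cannot be two disjoint such blocks. So there is no partition into three blocks, and
$$N=(R-1)!-\sum_J|J|!\,(R-1-|J|)!.\tag{4}$$
Here $J$ runs over the sets of indexed parts of $\Lambda^+$ with sum $n$, and $|J|$ is the cardinality.

(b) If the cut is not good, Lemma 2 gives $N=0$. No $J$ contains $e$. So (4) counts the orderings of the other $R-1$ parts in which no initial segment has sum $n$. Thus every ordering has such a segment. Fix one such segment $J$.

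The other parts have sum $p+n-e$, which is at least $n$ and is different from $n$. Hence $e<p$, and $J$ is a nonempty proper subset of the other parts. If these parts are not all equal, choose $x\in J$ and $y\notin J$ among them with different values. An ordering that starts with $J\setminus\{x\}$, then $y$, then $x$ has consecutive partial sums $n-x$, $n-x+y$, $n+y$. It skips $n$, a contradiction. So the other parts are all equal, and their common value divides $n$.

(c) The modified lists have $R$ entries, so we may assume $R\le p$. Then $N\ge0$ by Lemma 2. Let $N_i$ be the number (4) for the cut obtained by moving the $i$th part. Then
$$N_i=(R-2)!-\sum_{J\ni i}(|J|-1)!\,(R-1-|J|)!.$$
Summing over $i$ gives $\sum_iN_i=N+(R-2)!>0$. So some $N_i$ is positive. ∎

Write the parts of $\Lambda$ as $e_1\le\dots\le e_r$. Call $\Lambda$ *periodic* if
$$\Lambda=(e,c^a)\quad\text{with } e<p,\ c\ge2,\ c\mid k,$$
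where $e$ may be smaller or larger than $c$. In that case put $m(\Lambda)=k/c$. Otherwise let $m(\Lambda)$ be the least $m$ with $e_1+\dots+e_m\ge k$. In both cases
$$m(\Lambda)>k(r-1)/d.\tag{5}$$
Indeed, $r-1=a<d/c$ in the periodic case, and $k\le md/r$ in the other.

**Lemma 5.** Assume $2k<p$. Let $\Lambda$ be a partition of $d$ that is not a hook and has no part $p$. Put $m=m(\Lambda)$.

(i) If $\Lambda$ is not periodic, it has a good cut of type $(m,0)$ or $(m,1)$. It also has a good cut of type $(s,1)$ for each $2\le s<m$.

(ii) If $\Lambda$ is periodic, it has a good cut of type $(m,0)$ with profile $(c^m)$. For each $2\le s\le m$ it also has a good cut of type $(s,2)$ with profile $(n-1,1,c^{s-2})$, where $n=k-c(s-2)$.

In each case we call the first cut listed the *top cut*.

*Proof.* (i) If $e_1+\dots+e_m=k$, let $\Lambda^-$ consist of these parts and let $\mu$ be empty. Otherwise take $\Lambda^-=(e_1,\dots,e_{m-1})$ and $\mu=(k-|\Lambda^-|)$. Lemma 4(a) applies in both cases.

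Now let $2\le s<m$. Take $\Lambda^-=(e_1,\dots,e_{s-1})$ and $\mu=(n)$, where $n=k-|\Lambda^-|>e_s$.

If $e_r\le n$, apply Lemma 4(c) to the cut with $\Lambda^-=(e_1,\dots,e_{s-2})$ and $\mu=(n+e_{s-1})$. This gives a good cut of type $(s,1)$.

Suppose that $e_r>n$ and that our cut is not good. By Lemma 4(b), $e_r<p$ and $e_s=\dots=e_{r-1}=c$ with $c\mid n$. These copies of $c$ have sum greater than $n>c$, so there are at least two of them.

If $e_1=c$, then $c\mid k$ and $\Lambda$ is a hook or is periodic, which is excluded. So $e_1<c$. Exchange $e_1\in\Lambda^-$ with a copy of $c$ in $\Lambda^+$, and replace $n$ by $n-c+e_1$, which lies strictly between $0$ and $e_r$. The parts of $\Lambda^+$ other than $e_r$ are no longer all equal. By Lemma 4(b), the new cut is good.

(ii) We have $ca=d-e>k$. So $\Lambda^-=(c^m)$ defines a cut, which is good by Lemma 4(a).

For the other cuts take $\Lambda^-=(c^{s-2})$ and $\mu=(n-1,1)$. Note that $c\mid n$ and $2c\le n\le k$. The list consists of $b=(p+n-e)/c$ copies of $c$ and three *marked* entries $e$, $-1$, $1-n$.

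Every block contains a marked entry, because $c\nmid p$. A block with exactly one marked entry cannot have integer sum $0$, because $c$ divides neither $1$ nor $n-1$. So it has sum $p$. The total sum is $p$, so there is no partition into three blocks.

In a partition into two blocks, one block consists of a single marked entry $x$ and $j=(p-x)/c$ copies of $c$. This requires $c(b-j)=n-e+x\ge0$. Each $x$ that occurs contributes
$$\binom bj\,j!\,(b-j+1)!=b!\,(n-e+x+c)/c$$
to the sum in Lemma 2. Since $(M-2)!=(b+1)!$, we get
$$cN/b!=(p+n-e+c)-\sum_{x\text{ occurring}}(n-e+x+c).$$

The entry $x=e$ subtracts at most $n+c$. If $e\ge n$, the other two marked entries do not occur, and $cN/b!\ge p-e>0$. If $e<n$, they subtract at most $n-e-1+c$ and $c$ respectively. Then $cN/b!>p-n-2c\ge p-2k>0$. In both cases the cut is good. ∎

## 6. Descent on the degree

**Proposition 6.** Let $\delta\in\{1,\dots,5\}$. Suppose there are at least $11$ integers $k$ with
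$$60\le k\le d/7,\qquad d-k\text{ prime},\qquad\gamma(k)\le\delta .$$
Then $\gamma(d)\le\delta+2$.

*Proof.* By Lemma 1 and (R3), it suffices to realize a triple of degree $d$ and genus $g\ge\delta+2\ge3$ that contains no hook.

Let $E_j$ be the sum of the $j$ smallest parts of $\Lambda_1$, when it has that many parts. Choose $k$ among the given integers so that $p=d-k$ is not a part of any $\Lambda_i$ and
$$k\notin\{E_1,E_2,E_3,E_4,\ E_1+1,E_2+1,E_3+1\}.\tag{6}$$
Each $\Lambda_i$ has at most one part exceeding $d/2$, so at most $10$ values are excluded.

Put $m_i=m(\Lambda_i)$ and $U=m_1+m_2+m_3$. By (5), $k\le d/7$ and $g\ge3$,
$$U>\frac{k(d-1-2g)}d\ge k-\frac{2g+1}7\ge k+5-2g.\tag{7}$$

First suppose that all three partitions are periodic with $c=2$. Lemma 5(ii) gives good cuts with profiles
$$(k-1,1),\qquad(3,1,2^{k/2-2}),\qquad(2^{k/2}).$$
These form a triple of genus $0$, which is realizable by (R3). Here $S=k+2$ and $T=4$, so $S-2T=k-6\ge k-2g$, and Theorem 3 applies. We exclude this case from now on.

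It suffices to find good cuts with
$$S\equiv k\ (\mathrm{mod}\ 2),\qquad S\le k+2-2\delta,\qquad T\ge1,\qquad S-2T\ge k-2g.\tag{8}$$
Indeed, the first two conditions make $(\nu_1,\nu_2,\nu_3)$ a triple of degree $k$ and genus at least $\delta$. No $\nu_i$ equals $(1^k)$, since $S\le k$. This triple is realizable because $\gamma(k)\le\delta$, so Theorem 3 applies. Note that $k+2-2\delta\ge k-8$.

**Case 1: $U\le3k/4$.** By (7), $2g+1>7k/4$, so $k-2g<-44$. Hence the second and fourth conditions of (8) hold whenever $S\le U+2$ and $T\le4$. It remains to arrange the parity of $S$ and $T\ge1$.

If some $m_i\ge4$, use the top cuts of the other two partitions. For $\Lambda_i$, Lemma 5 provides good cuts with $s=2$ and with $s=3$, each with $t\in\{1,2\}$. One of them gives the right parity.

If all $m_i\le3$, let $j$ be least with $E_j\ge k$. Then $j\le m_1+1\le4$. Put $n=k-E_{j-1}$, with $E_0=0$. By (6), $n\ge2$ and $n$ is less than the $j$th smallest part of $\Lambda_1$. Let $\Lambda_1^-$ consist of the $j-1$ smallest parts. By Lemma 4(a), both $\mu=(n)$ and $\mu=(n-1,1)$ give good cuts, of types $(j,1)$ and $(j+1,2)$. With the top cuts of $\Lambda_2$ and $\Lambda_3$, one of them satisfies (8).

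**Case 2: $U>3k/4$.** Let $S_0$ be the largest integer with $S_0\equiv k\pmod 2$ and $S_0\le\min(U,\,k+2-2\delta)$. Then $S_0\ge\min(U-1,k-8)$. By (7) and $g\ge\delta+2$, we also have
$$S_0\ge k+6-2g .$$
So (8) holds if $S=S_0$ and $1\le T\le3$. It also holds if $S=S_0-2$ and $1\le T\le2$.

Suppose $S_0=U$. The three top cuts have $S=S_0$ and $T\le3$, so we are done unless $T=0$. In that event choose $i$ with $m_i>k/4$, and replace its top cut by a cut from Lemma 5 with $s_i=m_i-2$. Then $S=S_0-2$ and $T\in\{1,2\}$.

Suppose $S_0<U$, and let $z$ be the number of periodic partitions. We *freeze* some partitions at their top cuts:

- none, if $z=0$;
- one periodic partition, if $z=1$ or $z=2$;
- two partitions with the smallest $m_i$, if $z=3$.

For each unfrozen partition, Lemma 5 allows any $s_i$ with $\min(2,m_i)\le s_i\le m_i$, where we use the top cut when $s_i=m_i$. A frozen partition has $t=0$. An unfrozen one has $t\le2$ if it is periodic and $t\le1$ otherwise. So $T\le3$ for all these choices, and $T\ge1$ whenever $S<U$.

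The resulting values of $S$ fill an interval of integers $[L,U]$. It remains to check that $L\le\min(U-1,k-8)$, since then $S=S_0$ is attained.

If $z\le2$, then $L\le k/2+4$. This suffices because $U>3k/4$ and $k\ge60$.

If $z=3$, order the partitions so that $m_1\ge m_2\ge m_3$. Then $m_1>k/4$, so $L=U-m_1+2\le U-1$. Not all three values of $c$ equal $2$, so $m_3\le k/3$. Therefore $L\le2+k/2+k/3\le k-8$. ∎

## 7. Proofs of the main theorems

The lower bound comes from a known obstruction, the emptiness of the stratum $\mathcal Q(3,1)$ of quadratic differentials [MS].

**Lemma 7.** For even $d\ge8$ we have $\gamma(d)\ge3$.

*Proof.* The datum
$$(2^{d/2}),\quad(2^{d/2}),\quad(2^{d/2}),\quad(5,3,2^{d/2-4})$$
has genus $2$. Suppose it is realized, with branch values $b_1,\dots,b_4\in\mathbb C$. The pullback of $dz^2/\prod(z-b_i)$ has order $e-2$ at a point of local degree $e$ over some $b_i$, and order $0$ elsewhere. So its divisor is $3Q+Q'$ with $Q\ne Q'$.

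In genus $2$, every holomorphic quadratic differential is a product of two holomorphic $1$-forms. Hence $2Q$ and $Q+Q'$ are both canonical divisors. Then $Q$ and $Q'$ are linearly equivalent, which is impossible. ∎

**Proof of Theorem A.** Let $d$ be an even number with $11$ representations $d=p+q$ as in (G). By (R1), Proposition 6 applies with $k=q$ and $\delta=1$, so $\gamma(d)\le3$. Together with (G) and Lemma 7, this proves part 2.

Let $d$ be large and odd. There are $\gg d/\log d$ primes $p$ in $[6d/7,\,13d/14]$. By part 2, all but $O(d/\log^2d)$ of the even numbers $k=d-p$ satisfy $\gamma(k)=3$. Proposition 6 with $\delta=3$ gives $\gamma(d)\le5$.

Let $d$ be large and even. For primes $p$ in the same interval, $k=d-p$ is odd and at least $d/14$, so $\gamma(k)\le5$. Proposition 6 with $\delta=5$ gives $\gamma(d)\le7$. This proves part 1.

By part 1, only finitely many degrees carry an exceptional datum of genus at least $7$. By (R2), each degree $d\neq4$ carries only finitely many exceptional data. This proves part 3. ∎

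**Proof of Theorem B.** Let $f\le g+1$ be the number of partitions with no part $1$.

If the triple contains a hook, (R3) applies. Indeed, when $g=0$ we have $f\le 1$, so one of the other two partitions has a part $1$.

Otherwise no part equals $p$, and we take $k=1$. Each $\Lambda_i$ has a cut of type $(1,1)$, with $\Lambda_i^+=\Lambda_i$ and $\mu=(1)$. It is good by Lemma 4(b), since $\Lambda_i$ is not a hook. If $\Lambda_i$ has a part $1$, it also has a good cut of type $(1,0)$, by Lemma 4(a).

So we can arrange $S=3$ and $T=\max(1,f)\le g+1$. Then $S-2T\ge1-2g$, and Theorem 3 applies with $Y$ the identity cover.

The last assertion follows from Lemmas 1 and 7. ∎

## References

[Bo] G. Boccara, *Cycles comme produit de deux permutations de classes données*, Discrete Math. 38 (1982), 129–142.

[BP] F. Baroni, C. Petronio, *Solution of the Hurwitz problem with a length-2 partition*, Illinois J. Math. 68 (2024), 479–511.

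[BWZ] I. Bouw, S. Wewers, L. Zapponi, *Deformation data, Belyi maps, and the local lifting problem*, Trans. Amer. Math. Soc. 361 (2009).

[EKS] A. Edmonds, R. Kulkarni, R. Stong, *Realizability of branched coverings of surfaces*, Trans. Amer. Math. Soc. 282 (1984), 773–790.

[FR] *Fixed-residue differentials and collision diagonals in positive characteristic*, arXiv:2612.42858.

[He] Y. Henrio, *Arbres de Hurwitz et automorphismes d'ordre p des disques et des couronnes p-adiques formels*, preprint, 2000.

[LS] X. Liu, T. Sun, B. Xu, Y. Ye, Y. Zhou, *Reduction of Zieve's conjecture on the Hurwitz problem to three branch points*, arXiv:2609.23663.

[MS] H. Masur, J. Smillie, *Quadratic differentials with prescribed singularities and pseudo-Anosov diffeomorphisms*, Comment. Math. Helv. 68 (1993), 289–307.

[Su] T. Sugiyama, *The moduli space of polynomial maps and their fixed-point multipliers*, Adv. Math. 322 (2017).

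[SWZ] J. Song, H. Wen, Z. Zhang, *The Hurwitz existence problem in prime degree*, arXiv:2609.20572.

[SX] J. Song, B. Xu, *On rational functions with more than three branch points*, arXiv:1510.06291.

[V] R. C. Vaughan, *The Hardy–Littlewood Method*, 2nd ed., Cambridge University Press, 1997.

[W1] S. Wewers, *Three point covers with bad reduction*, J. Amer. Math. Soc. 16 (2003), 991–1032.

[W2] S. Wewers, *Reduction and lifting of special metacyclic covers*, Ann. Sci. École Norm. Sup. 36 (2003), 113–138.

[WL] Y. Wang, B. Li, Y. Zhou, Z. Wei, Y. Ye, Y. Shi, B. Xu, *The Hurwitz existence problem and the prime-degree conjecture: a computational perspective*, arXiv:2512.06545.
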